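\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{float,algorithm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[1]{\langle#1\rangle}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cen}{cen}

\title{Beyond Jung: The Sharp Constant for Streaming\\ Minimum Enclosing Ball and $k$-Center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of enclosing a stream of points in $\R^d$ in a small ball, using one pass and space polynomial in $d$. Agarwal and Sharathkumar proved that the approximation factor cannot be less than $\frac{1+\sqrt2}{2}\approx1.207$, and Chan and Pathak proved that $1.22$ is achievable. What is the right constant?

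We show that it is exactly $2/\sqrt e\approx1.2131$. A deterministic algorithm attains $2/\sqrt e+\eps$ while storing $O(\eps^{-2}\log\frac1\eps)$ points, and every randomized algorithm attaining $2/\sqrt e-\eps$ needs $e^{\Omega(\eps^2d)}$ bits. The threshold is the same for covering the stream by $k$ balls, for every fixed $k$; the previous factor for $k\ge2$ was $1.8+\eps$. We also consider space polynomial in both $d$ and $k$, where we improve the factor from $2+\eps$ to a constant strictly below $\sqrt2$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

The minimum enclosing ball is one of the most basic summaries of a data set: given $p_1,\dots,p_n\in\R^d$, find the smallest ball that contains them all. The Euclidean $k$-center problem asks more generally for $k$ balls, centered anywhere, that cover the points with the smallest common radius $\OPT_k$. In the streaming model the points are read once, in an arbitrary order, and space means the memory kept from one point to the next. An algorithm is \emph{$\alpha$-approximate} if it outputs at most $k$ balls of radius at most $\alpha\cdot\OPT_k$ whose union contains every point of the stream.

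In low dimension the problem is well understood, and any factor $1+\eps$ is achievable in space independent of $n$~\cite{Zar08}. That space is exponential in $d$, however.

\paragraph{High-dimensional streams.}
With space polynomial in $d$, a constant factor must be lost even for $k=1$. Zarrabi-Zadeh and Chan~\cite{ZC06} gave a $\frac32$-approximation that stores a single ball. Agarwal and Sharathkumar~\cite{AS15} improved the factor to $\frac{1+\sqrt3}{2}+\eps$, and showed that no constant below $\frac{1+\sqrt2}{2}$ is possible. Chan and Pathak~\cite{CP14} then refined the analysis of the same algorithm. Since 2011, the optimal constant $\alpha_1$ has thus been known to satisfy
\[
1.2071\ldots=\frac{1+\sqrt2}{2}\le\alpha_1\le1.22,
\]
and to our knowledge neither side has been improved.

The gap is wider for more balls. Kim and Ahn~\cite{KA15} achieve $1.8+\eps$ for every fixed $k$. In space polynomial in both $k$ and $d$, the best factor we know of is $2+\eps$~\cite{MK08,Guh09}, which holds in every metric space and makes no use of Euclidean geometry.

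\paragraph{Our contributions: the sharp constant.}
We determine the optimal constant for every fixed $k$. It does not depend on $k$, and equals
\[
\kappa:=\frac{2}{\sqrt e}=1.21306\ldots
\]

\begin{theorem}\label{thm:upper}
For every $k,d\ge1$ and $0<\eps\le\frac12$, there is a deterministic one-pass $(\kappa+\eps)$-approximate algorithm for $k$-center in $\R^d$ that stores
\[
k^{O(k/\eps^2)}\cdot O\left(\frac1{\eps^2}\log\frac1\eps\right)
\]
input points. In particular, $O(\eps^{-2}\log\frac1\eps)$ points suffice for the minimum enclosing ball.
\end{theorem}

The matching lower bound holds for randomized algorithms, and even if only the radius is requested.

\begin{theorem}\label{thm:lower}
There is a constant $C$ with the following property. Let $k\ge1$, $0<\eps<\frac1{10}$, $n\ge C(k+\frac1\eps)$ and $d\ge C\eps^{-2}\log n$. Suppose that on every stream of $n$ points in $\R^d$, a randomized one-pass algorithm outputs a number $R$ with
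\[
\OPT_k\le R\le(\kappa-\eps)\cdot\OPT_k
\]
with probability at least $\frac23$. Then it uses at least $\eps^3n/C$ bits of space. This holds even if all coordinates are integers of $O(\log\frac{dk}{\eps})$ bits.
\end{theorem}

For fixed $k,\eps$ and large $d$, taking $n$ as large as the theorem allows gives a bound of $e^{\Omega(\eps^2d)}$ bits.

\paragraph{Our contributions: many centers.}
The space in Theorem~\ref{thm:upper} is exponential in $k$. In polynomial space, a natural algorithm based on simplices gets arbitrarily close to the factor $\sqrt2$. We show that one can go below this as well.

\begin{theorem}\label{thm:many}
There are constants $\tau,C>0$ such that, for every $k,d\ge1$, there is a deterministic one-pass $(1-\tau)\sqrt2$-approximate algorithm for $k$-center in $\R^d$ that stores at most $(2k)^C$ input points.
\end{theorem}

Our proof gives $\tau=10^{-6}$ and a very large $C$. This theorem is about space only. Running time polynomial in $k$ is not to be expected, since any factor below $1.822$ is NP-hard to achieve even offline~\cite{FG88}.

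Theorem~\ref{thm:upper} is proved in Section~\ref{sec:details}, Theorem~\ref{thm:lower} in Appendix~\ref{app:lower}, and Theorem~\ref{thm:many} in Appendix~\ref{app:many}.

\paragraph{Summary.}
Up to an additive $\eps$, the bounds on the approximation factor are as follows.
\begin{center}
\begin{tabular}{lcc}
\hline
 & Previously & This paper\\
\hline
$k=1$, space $\mathrm{poly}(d)$ & $[1.207,\ 1.22]$ & exactly $2/\sqrt e$\\
fixed $k\ge2$, space $\mathrm{poly}(d)$ & $[1.207,\ 1.8]$ & exactly $2/\sqrt e$\\
all $k$, space $\mathrm{poly}(k,d)$ & $[1.207,\ 2]$ & $[2/\sqrt e,\ (1-\tau)\sqrt2]$\\
\hline
\end{tabular}
\end{center}

\subsection{Related Work}

\paragraph{Jung's theorem and sharp constants.}
Jung's theorem~\cite{Jun01} says that a set of diameter $2$ in $\R^d$ fits in a ball of radius $\sqrt{2d/(d+1)}<\sqrt2$, and that the regular simplex is extremal. It is used in robust statistics to combine one-dimensional estimates~\cite{DKK+18}.

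Our approach to going below $\sqrt2$ in Theorem~\ref{thm:many} comes from the work of Gupta, Hopkins and Price~\cite{GHP23} on mean estimation. They consider the minimum enclosing ball of everything consistent with what the estimator knows, and ask whether the extremal configuration for Jung's theorem can really be forced. Under adversarial corruption it can, through indistinguishable inputs, and the geometric constant is the true one. Under heavy tails it cannot: the bound would have to be tight in several directions at once, and in that case a second estimator does better. We carry the second argument over to streaming, which~\cite{GHP23} does not consider. Theorems~\ref{thm:upper} and~\ref{thm:lower} resemble the first, with a new Jung-type inequality.

\paragraph{Enclosing balls and $k$-center.}
For $k=1$ the algorithm in Theorem~\ref{thm:upper} is essentially the \emph{blurred ball cover} of~\cite{AS15}, whose space was reduced to $O(\eps^{-2}\log\frac1\eps)$ points by Halld\'orsson, Matsakis and Vesel\'y~\cite{HMV25}. What is new for $k=1$ is the tight analysis and the lower bound. For larger $k$ we guess the clusters of the stored points, as in the offline algorithm of B\u adoiu, Har-Peled and Indyk~\cite{BHI02}. We find the scale of the optimum by the doubling algorithm of~\cite{CCFM04} with parallel restarts, in the manner of~\cite{MK08,Guh09}. For recent work on the offline problem, see~\cite{BBC+26}.

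\paragraph{Other tools.}
Our lower bound is a many-stage version of the two-stage construction in~\cite{AS15}. Each stage is analyzed by the standard information-theoretic argument for the Index problem; chained Index problems also appear in~\cite{CDK19}. The comparison step in our geometric inequality is the classical argument behind Kirszbraun's theorem~\cite{Kir34}, and the curve we compare with is Wilson's helix~\cite{Wil35}. The data structure for many centers is a Euclidean analogue of the sunflower argument of Erd\H os and Rado~\cite{ER60}, and its analysis uses Maurey's sampling argument~\cite{Pis81}.

\section{Proof Overview}

We write $B(c,r)$ for the closed ball with center $c$ and radius $r$. The minimum enclosing ball of a compact set $K$ has center $\cen(K)$ and radius $\rad(K)$.

\subsection{The Sharp Algorithm}

\paragraph{High-level goal.}
Let $k=1$ and $\OPT_1=1$, and ignore terms of order $\eps$. The algorithm stores a point only if it falls noticeably outside the minimum enclosing ball of the points stored so far. This produces a short sequence of balls $B(c_i,r_i)$ with growing radii $r_i\le1$. A discarded point could be anywhere in their union, so we output the minimum enclosing ball of the union. How large can that be?

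The minimum enclosing balls of nested sets satisfy
\begin{equation}\label{eq:chain}
\norm{c_i-c_j}^2\le|r_i^2-r_j^2|.
\end{equation}
So every ball lies within $r_i+\sqrt{1-r_i^2}\le\sqrt2$ of the last center. If there are only two balls, moving the center improves this to $\frac{1+\sqrt2}{2}$, the constant in the earlier lower bound. But longer sequences are worse, and we need a Jung-type theorem that handles all of them.

\paragraph{A helix in place of the simplex.}
The simplex is extremal for Jung's theorem because it makes every pairwise constraint tight. The constraints~\eqref{eq:chain} can also all be tight. Center a ball of radius $\sqrt t$ at the point
\[
h(t):=\mathbf 1_{[0,t]}\in L^2[0,1],\qquad 0\le t\le1,
\]
and note that $\norm{h(s)-h(t)}^2=|s-t|$.

To guess the enclosing ball $B(\phi,R)$ of this family, observe that $\norm{\phi-h(t)}^2$ has derivative $1-2\phi(t)$. Where the balls touch the enclosing sphere, this squared distance is $(R-\sqrt t)^2$, which gives $\phi(t)=R/(2\sqrt t)$. We use this formula for $t\ge R^2/4$ and set $\phi=1$ before that. Touching at $t=R^2/4$ then requires $\log(4/R^2)=1$, that is, $R=2/\sqrt e$.

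\paragraph{Handling $k>1$.}
We keep one sequence of balls per cluster. When a point must be stored we do not know its cluster, so we try all $k$. Each branch stores $O(k/\eps^2)$ points, every branch gives a valid cover, and one branch agrees with the optimal clustering.

\subsection{Lower Bound}

We reveal a randomly rotated discrete helix, one step at a time. After step $j$ we insert many points of the $j$th ball, in random directions among those not yet revealed. These points are almost orthogonal to all later steps, so by Pythagoras they lie almost inside the last ball. The optimum is then about $1$.

In a second instance, we replace one point in each stage by the point of the $j$th ball that touches the enclosing sphere of the whole helix. This raises the optimum to about $\kappa$. The planted point is special only in relation to \emph{later} steps. When it arrives, it has the same distribution as the other points of its stage, and an algorithm with little memory retains almost no information about it.

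\subsection{Many Centers}

\paragraph{Simplices locate centers.}
Consider the points that arrive in a ball $B(z,\rho)$. Either they can be passed to $O(k)$ slightly smaller balls, or they include many times $k$ points that lie near the boundary and are spread out like the vertices of a regular simplex. In the first case we recurse, to constant depth. In the second, many of those points share an optimal cluster. They are nearly extremal for Jung's theorem, and this forces the center $c$ of that cluster to satisfy $\norm{z-c}^2+\rho^2\le\OPT_k^2$, up to a small error. All of $B(z,\rho)$ is then within about $\sqrt2\cdot\OPT_k$ of $c$, so later points in this ball can be dropped.

\paragraph{A better constant than $\sqrt2$.}
The bound $\sqrt2$ can be tight only near one point of the ball, the pole $2z-c$. If the balls belonging to $c$ all lie on one side of $c$, we shift $c$ toward them and gain a constant. If they surround $c$, then $c$ is close to the average of a constant number of their centers, and the algorithm can enumerate these averages. For each average it remembers the farthest point dropped in each later ball. Either no dropped point is near the pole, or all those near the pole are close to a remembered input point. Both cases give a constant better than $\sqrt2$.

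\section{Proof Details -- The Sharp Algorithm}\label{sec:details}

This section proves Theorem~\ref{thm:upper}. We use three standard facts about enclosing balls, which are stated and proved in Appendix~\ref{app:geometry}.

\subsection{Chains of Balls}

\begin{definition}[Chain]
A finite family of balls $B(c_i,r_i)$ in $\R^d$ is a \emph{chain} if~\eqref{eq:chain} holds for all $i,j$.
\end{definition}

\begin{lemma}[Nested Sets Give Chains]\label{lem:nested}
Let $S\subseteq S'$ be finite nonempty sets with minimum enclosing balls $B(c,r)$ and $B(c',r')$. Then $\norm{c-c'}^2\le r'^2-r^2$. Moreover, if some $p\in S'$ has $\norm{p-c}>r+\gamma$ with $\gamma>0$, then $r'^2>r^2+\gamma^2/4$.
\end{lemma}
\begin{proof}
The first claim is Lemma~\ref{lem:pythagoras} with $x=c'$. For the second, let $g=\sqrt{r'^2-r^2}$. Both $\norm{c-c'}$ and $r'-r$ are at most $g$, so
\[
r+\gamma<\norm{p-c}\le r'+\norm{c-c'}\le r+2g.\qedhere
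\]
\end{proof}

\subsection{A Jung Theorem for Chains}

Recall that $h(t)=\mathbf 1_{[0,t]}$, and define $\phi\in L^2[0,1]$ by
\[
\phi(s):=\min\{1,(es)^{-1/2}\}.
\]

\begin{lemma}[Center of the Helix]\label{lem:helix}
For all $t\in[0,1]$ we have $\norm{\phi-h(t)}\le\kappa-\sqrt t$, with equality if $t\ge1/e$.
\end{lemma}
\begin{proof}
Since $\norm\phi^2=\frac1e+\int_{1/e}^1\frac{ds}{es}=\frac2e$,
\[
\norm{\phi-h(t)}^2=\frac2e-2\int_0^t\phi(s)\,ds+t.
\]
For $t\ge1/e$ the integral is $2\sqrt{t/e}-1/e$, and the right side is $\frac4e-4\sqrt{t/e}+t=(\kappa-\sqrt t)^2$. For $t\le1/e$ the integral is $t$, and the right side is
\[
\frac2e-t=(\kappa-\sqrt t)^2-2\left(e^{-1/2}-\sqrt t\right)^2.\qedhere
\]
\end{proof}

\begin{theorem}[Jung's Theorem for Chains]\label{thm:chain}
The union of a chain of balls of radius at most $r$ is contained in a ball of radius $\kappa r$.
\end{theorem}
\begin{proof}
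The case $r=0$ is trivial, so rescale to $r=1$. Let $B(y,R)$ be the minimum enclosing ball of the union. By Lemma~\ref{lem:contact}, there is a random index $I$ with $\E c_I=y$ such that $\norm{c_I-y}=R-r_I$ always. Let $I'$ be an independent copy of $I$. Applying Lemma~\ref{lem:variance}, the chain condition, Lemma~\ref{lem:variance} again, and Lemma~\ref{lem:helix},
\begin{align*}
\E(R-r_I)^2&=\tfrac12\E\norm{c_I-c_{I'}}^2\\
&\le\tfrac12\E\norm{h(r_I^2)-h(r_{I'}^2)}^2\\
&\le\E\norm{h(r_I^2)-\phi}^2\\
&\le\E(\kappa-r_I)^2.
\end{align*}
Since $r_I\le1<\kappa$, this is impossible if $R>\kappa$.
\end{proof}

Lemma~\ref{lem:discrete} shows that the constant $\kappa$ cannot be improved.

\subsection{Algorithm for a Known Scale}

We first suppose that an upper bound $\sigma$ on the optimum is given, and allow an additive error proportional to $\sigma$.

\begin{definition}[$(\alpha,A)$-Routine]\label{def:routine}
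An \emph{$(\alpha,A)$-routine} is a one-pass algorithm with parameters $k,\eps,\sigma$ and the following guarantee. If its stream can be covered by $k$ balls of radius $r\le\sigma$, then it outputs at most $k$ balls of radius at most $\alpha r+A\eps\sigma$ that cover the stream.
\end{definition}

\begin{algorithm}[H]
\caption{\textsc{ChainCover}}\label{alg:chain}
\smallskip
\textbf{Input parameters:} Number of balls $k$, accuracy $\eps$, scale $\sigma$.
\begin{enumerate}
\item A \emph{state} is a tuple $(S_1,\dots,S_k)$ of ordered lists of input points. Begin with one state, whose lists are all empty.
\item When a point $p$ arrives, do the following for each current state.
\begin{itemize}
\item If $\norm{p-\cen(S_a)}\le\rad(S_a)+\eps\sigma$ for some nonempty $S_a$, keep the state as it is.
\item Otherwise replace it by $k$ states, the $a$th of which has $p$ appended to $S_a$. Delete any of these in which some list has radius greater than $\sigma$.
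\end{itemize}
\item At the end, for each state and each of its nonempty lists $S_a$, let $F_a$ be the union of the balls $B(\cen(S),\rad(S)+\eps\sigma)$ over the nonempty prefixes $S$ of $S_a$.
\item Choose the state minimizing $\max_a\rad(F_a)$. Return the minimum enclosing balls of its sets $F_a$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:routine}
\textsc{ChainCover} is a $(\kappa,1)$-routine. It stores at most $Lk^L$ points, where $L=k(1+4/\eps^2)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:nested}, appending a point to a nonempty list raises its squared radius by more than $\eps^2\sigma^2/4$. Hence a surviving list has at most $1+4/\eps^2$ points, and a surviving state has at most $L$. The current states are therefore leaves of a $k$-ary tree of depth at most $L$, which gives the space bound.

Every state yields a cover. Indeed, after $p$ is processed it lies within $\rad(S_a)+\eps\sigma$ of $\cen(S_a)$ for one of the lists of the state, and that list remains a prefix in all descendants of the state.

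Finally, fix a cover of the stream by balls $B_1,\dots,B_k$ of radius $r\le\sigma$. By induction, some state always has $S_a\subseteq B_a$ for every $a$: when it branches on a point $p\in B_a$, its $a$th child has the same property and is not deleted. In this state, Lemma~\ref{lem:nested} shows that the minimum enclosing balls of the prefixes of $S_a$ form a chain, and their radii are at most $r$. So $\rad(F_a)\le\kappa r+\eps\sigma$ by Theorem~\ref{thm:chain}.
\end{proof}

\subsection{Final Algorithm}

We remove the need for $\sigma$ by tracking a crude estimate $\Delta$ of the optimum and running a few scales in parallel.

\begin{algorithm}[H]
\caption{\textsc{AllScales}}\label{alg:scales}
\smallskip
\textbf{Input parameters:} Number of balls $k$, accuracy $\eps\le\frac12$, an $(\alpha,A)$-routine.
\begin{enumerate}
\item Begin with $Z=\emptyset$ and $\Delta=0$. Call $\sigma\in\{2^i:i\in\Z\}$ \emph{live} if $\Delta\le\sigma<\Delta/\eps$.
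\item When a point $p$ arrives, let $Z_0,\Delta_0$ be the current values of $Z,\Delta$.
\begin{itemize}
\item If no point of $Z$ is within $\Delta$ of $p$, add $p$ to $Z$.
\item If now $|Z|=k+1$, let $\mu$ be the least distance between two points of $Z$. Set $\Delta=4\mu$, and replace $Z$ by a maximal subset with pairwise distances greater than $2\mu$.
\item Discard the copies of the routine whose scales are no longer live. For each newly live scale, start a copy and feed it $Z_0$. Then feed $p$ to every copy.
\end{itemize}
\item At the end, if $\Delta=0$, return the points of $Z$ as balls of radius $0$. Otherwise take the output of the copy with $\Delta\le\sigma<2\Delta$, enlarge its radii by $\eps\sigma$, and return the result.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:scales}
\textsc{AllScales} is $(\alpha+16(A+1)\eps)$-approximate. It keeps at most $\lceil\log_2\frac1\eps\rceil$ copies of the routine, and the stream of each copy can be covered by $k$ balls whose radius is the scale of that copy.
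\end{lemma}
\begin{proof}
Let $\OPT_k$ refer to the points seen so far. We claim that after each point:
\begin{enumerate}
\item[(i)] $|Z|\le k$, and the points of $Z$ are more than $\Delta/2$ apart;
\item[(ii)] every point seen is within $\Delta$ of $Z$;
\item[(iii)] $\Delta\le8\,\OPT_k$.
\end{enumerate}
Only a step in which $|Z|$ reaches $k+1$ needs checking. There $\mu>\Delta_0/2$, so $\Delta$ increases. The closest pair cannot both remain in $Z$, which gives (i). Every point is within $\Delta_0+2\mu<4\mu$ of the new $Z$, which gives (ii). Two of the $k+1$ points share an optimal ball, so $\mu\le2\,\OPT_k$, which gives (iii).

By (i) and (ii), every live scale has $\sigma\ge\Delta\ge\OPT_k$. There are at most $\lceil\log_2\frac1\eps\rceil$ live scales. A newly live scale satisfies $\sigma\ge\Delta\ge\Delta_0$ and was not live before, so $\Delta_0\le\eps\sigma$. Thus its copy sees only input points, and by (ii) every input point is within $\eps\sigma$ of one that it sees.

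If $\Delta=0$ at the end, the output is exact. Otherwise the chosen scale is live, because $\eps\le\frac12$, and satisfies $\sigma\le16\,\OPT_k$ by (iii). The returned balls cover the whole stream and have radius at most $\alpha\,\OPT_k+(A+1)\eps\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Run \textsc{AllScales} with the routine \textsc{ChainCover} and accuracy $\eps/64$. By Lemmas~\ref{lem:routine} and~\ref{lem:scales}, the space is as claimed and the factor is $\kappa+\eps/2$.
\end{proof}

The spare $\eps/2$ allows the balls in step 4 of \textsc{ChainCover} to be computed approximately, by convex programming. For $k=1$, the time per point is therefore polynomial in $d$, $1/\eps$ and the bit length of the coordinates.

\section{Open Questions}

Several natural questions remain.
\begin{itemize}
\item What is the optimal factor in space polynomial in both $k$ and $d$? It lies between $2/\sqrt e$ and $(1-\tau)\sqrt2$. Is a factor below $2$ possible with a number of stored points nearly linear in $k$?
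\item Our lower bound uses the fact that the algorithm commits to a radius. What is the sharp constant if it reports only a center, and is charged the distance from that center to the farthest input point?
\item What is the sharp constant for two passes, or for any fixed number of passes?
\end{itemize}

\appendix

\section{Streaming Lower Bound}\label{app:lower}

\subsection{The Discrete Helix}

Let $e_1,\dots,e_m$ be the standard basis of $\R^m$, and for $j\in[m]$ set
\[
c_j=\frac{e_1+\dots+e_j}{\sqrt m},\qquad r_j=\sqrt{\frac jm}.
\]
Then $\norm{c_i-c_j}^2=|i-j|/m$, so the balls $B(c_j,r_j)$ form a chain.

\begin{lemma}\label{lem:discrete}
For $m\ge15$ there are points $z_j\in B(c_j,r_j)$ with $\rad(\{z_1,\dots,z_m\})\ge\kappa-3/m$.
\end{lemma}
\begin{proof}
Let $B(y,R)$ be the minimum enclosing ball of the union of the $B(c_j,r_j)$, so that $R\ge r_m=1$. We first show that $R\ge\kappa-3/m$.

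Let $T\in[1/e,1]$ be the random variable with $\Pr[T>s]=\phi(s)$ for $0<s<1$, and let $T'$ be an independent copy. Then $\E h(T)=\phi$. By Lemma~\ref{lem:variance} and the equality case of Lemma~\ref{lem:helix},
\[
\tfrac12\E|T-T'|=\E\norm{h(T)-\phi}^2=\E(\kappa-\sqrt T)^2.
\]
Let $J=\lceil mT\rceil$ and $J'=\lceil mT'\rceil$. We have $R-\sqrt T\ge R-r_J\ge\norm{c_J-y}$ and $|J-J'|/m\ge|T-T'|-1/m$. Using Lemma~\ref{lem:variance} once more,
\[
\E(R-\sqrt T)^2\ge\E\norm{c_J-y}^2\ge\frac{\E|J-J'|}{2m}\ge\E(\kappa-\sqrt T)^2-\frac1{2m}.
\]
If $R<\kappa$, it follows that
\[
\frac1{2m}\ge(\kappa-R)\,\E[\kappa+R-2\sqrt T]\ge(\kappa-R)(\kappa-1)\ge\frac{\kappa-R}5.
\]
So in all cases $R\ge\kappa-3/m>1$.

Now we choose the points. Call $j$ \emph{touching} if $\norm{c_j-y}=R-r_j$, a quantity that is positive because $R>1$. For touching $j$ let
\[
z_j=y+\frac{R}{R-r_j}(c_j-y),
\]
which has distance $r_j$ from $c_j$ and distance $R$ from $y$. For other $j$ let $z_j=c_j$. By Lemma~\ref{lem:contact}, $y$ is a convex combination of the touching $c_j$. Each touching $z_j-y$ is a positive multiple of $c_j-y$, so $y$ is also a convex combination of the touching $z_j$. By Lemma~\ref{lem:variance}, the mean squared distance from any point to these $z_j$, with the weights of that combination, is at least $R^2$.
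\end{proof}

\subsection{The Hard Streams}

Let $m=\lceil12/\eps\rceil$, $\eta=\eps/10$ and $N=\lfloor(n-k+1)/m\rfloor$. For $C$ large enough, the hypotheses of Theorem~\ref{thm:lower} give $d\ge2m$ and $N\ge n/(2m)$. Take the points $z_j$ of Lemma~\ref{lem:discrete}, and split each as
\[
z_j=a_j+b_j,\qquad a_j\in\mathrm{span}(e_1,\dots,e_j),\quad b_j\in\mathrm{span}(e_{j+1},\dots,e_m).
\]
Since $c_j\in\mathrm{span}(e_1,\dots,e_j)$,
\begin{equation}\label{eq:split}
\norm{a_j-c_j}^2+\norm{b_j}^2=\norm{z_j-c_j}^2\le j/m.
\end{equation}

Let $u_1,\dots,u_m$ be a uniformly random orthonormal frame in $\R^d$, and let $U:\R^m\to\R^d$ be the linear isometry with $Ue_i=u_i$. Let $\mathbb S_j$ be the unit sphere of the orthogonal complement of $u_1,\dots,u_j$. The stream has $m$ stages, which are independent given $U$. Each has one of two forms.
\begin{itemize}
\item If stage $j$ is \emph{plain}, it consists of the $N$ points $Ua_j+\norm{b_j}g_l$, where $g_1,\dots,g_N$ are independent and uniform on $\mathbb S_j$.
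\item If stage $j$ is \emph{planted}, we generate a plain stage and replace the point in a uniformly random position by $Uz_j$.
\end{itemize}
After the stages come the $k-1$ \emph{remote} points $10f,20f,\dots,10(k-1)f$, for a fixed unit vector $f$, and then enough copies of the origin to make the length $n$.

Every point that is not remote has norm at most $2$, so $\OPT_k\le2$. Each remote point is at distance at least $8$ from all the other points, so it needs a ball of its own. Therefore $\OPT_k$ is the radius of the minimum enclosing ball of the points that are not remote.

Let $H_j$ be the distribution in which stages $1,\dots,j-1$ are plain and stages $j,\dots,m$ are planted.

\begin{lemma}\label{lem:gap}
Under $H_1$, always $\OPT_k\ge\kappa-\eps/4$. Under $H_{m+1}$, we have $\OPT_k\le1+\eta$ with probability at least $\frac{11}{12}$.
\end{lemma}
\begin{proof}
Under $H_1$ the stream contains every $Uz_j$, so the first claim follows from Lemma~\ref{lem:discrete}.

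For the second, consider a point $p=Ua_j+\norm{b_j}g$ of a plain stage. Both $g$ and $U(c_m-c_j)$ are orthogonal to $U(a_j-c_j)$. By~\eqref{eq:split} and $\norm{c_m-c_j}^2=1-j/m$,
\begin{align*}
\norm{p-Uc_m}^2&=\norm{a_j-c_j}^2+\norm{b_j}^2+\norm{c_m-c_j}^2-2\norm{b_j}\inner{g,U(c_m-c_j)}\\
&\le1-2\norm{b_j}\inner{g,U(c_m-c_j)}.
\end{align*}
If $g$ is a uniform unit vector in $\R^D$ and $\norm w\le1$, then $\Pr[\inner{g,w}>\eta]\le e^{-D\eta^2/2}$~\cite[Lemma~2.2]{Bal97}. We apply this given $U$, with $w=-\norm{b_j}U(c_m-c_j)$ and $D=d-j\ge d/2$. Except with probability $ne^{-d\eta^2/4}$, every point of every stage is within $\sqrt{1+2\eta}\le1+\eta$ of $Uc_m$. This probability is at most $\frac1{12}$ for large $C$. The origin is at distance $1$ from $Uc_m$.
\end{proof}

\subsection{Indistinguishability}

An algorithm with $s$ bits of space has at most $2^s$ memory states. We let it know its position in the stream, and give it free access to its random string.

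\begin{lemma}\label{lem:hybrid}
For each $j\in[m]$, the outputs of an $s$-bit algorithm under $H_j$ and under $H_{j+1}$ are within total variation distance $\sqrt{s/(2N)}$.
\end{lemma}
\begin{proof}
If $b_j=0$ then $H_j=H_{j+1}$, so assume $b_j\ne0$ and let $v=Ub_j/\norm{b_j}$. Planting stage $j$ amounts to replacing one of its directions $g_l$ by $v$. Let $W$ consist of the vectors $u_1,\dots,u_j$, the points of the first $j-1$ stages, and the random string. Let $M$ be the memory state after stage $j$.

Under both distributions the first $j-1$ stages are plain, so their law given $U$ depends only on $u_1,\dots,u_{j-1}$. Hence, given $W$, the rest of the frame is uniformly random and $v$ is uniform on $\mathbb S_j$. Stage $j$ depends on the rest of the frame at most through $v$. So given $(W,v)$, the remainder of the stream is independent of $M$, and it has the same law under $H_j$ and $H_{j+1}$. It therefore suffices to compare the two laws of $(W,M,v)$.

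Let $g_1,\dots,g_N$ now denote the directions that actually appear in stage $j$. Under both distributions they are independent and uniform on $\mathbb S_j$ given $W$, so $(W,g_1,\dots,g_N,M)$ has the same law in both. Under $H_j$ we have $v=g_l$ for a uniform index $l$ that is independent of this tuple. Under $H_{j+1}$, the vector $v$ is a fresh uniform sample from $\mathbb S_j$.

For fixed $l$, the Kullback--Leibler divergence of the law of $(W,M,g_l)$ from the law of $(W,M,v)$ under $H_{j+1}$ is the conditional mutual information $I(M;g_l\mid W)$, in nats. Since the $g_l$ are independent given $W$,
\[
\sum_{l=1}^NI(M;g_l\mid W)\le I(M;g_1,\dots,g_N\mid W)\le s\log2\le s.
\]
By convexity of total variation, Pinsker's inequality and Cauchy--Schwarz, the distance between the two laws is at most
\[
\frac1N\sum_{l=1}^N\sqrt{\tfrac12I(M;g_l\mid W)}\le\sqrt{\frac s{2N}}.\qedhere
\]
\end{proof}

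\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Round each point to the grid $\frac{\eta}{\sqrt d}\Z^d$ before passing it to the algorithm. Up to scaling, the coordinates are then integers of $O(\log\frac{dk}\eps)$ bits. Rounding changes $\OPT_k$ by at most $\eta$. It uses no memory between points, so Lemma~\ref{lem:hybrid} still applies.

By Lemma~\ref{lem:gap}, under $H_{m+1}$ the output satisfies
\[
R\le(\kappa-\eps)(1+2\eta)<\kappa-\eps/2
\]
with probability at least $\frac23-\frac1{12}$. Under $H_1$ it satisfies $R\ge\kappa-\eps/4-\eta>\kappa-\eps/2$ with probability at least $\frac23$. The two outputs are thus at total variation distance at least $\frac14$. Summing Lemma~\ref{lem:hybrid} over $j$ gives $m\sqrt{s/(2N)}\ge\frac14$, so
\[
s\ge\frac N{8m^2}\ge\frac n{16m^3}\ge\frac{\eps^3n}{C}.\qedhere
\]
\end{proof}

\section{Improved Algorithm for Many Centers}\label{app:many}

We give a routine in the sense of Definition~\ref{def:routine} whose space is polynomial in $k$. Rescale so that $\sigma=1$, and set
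\[
\lambda=\eps^2,\qquad q=\lceil1/\lambda\rceil,\qquad\theta=\frac1{400},\qquad Q=\theta^{-2}.
\]

The routine maintains a forest. A node $v$ has a center $z_v$, a squared radius $t_v$, and a list of input points called its \emph{pivots}. Its ball is $B_v=\{x:\norm{x-z_v}^2\le t_v\}$, which is empty if $t_v<0$. The node has one child with center $z_v$, and one child with center $z_v+\lambda(x-z_v)$ for each pivot $x$. All its children have squared radius $t_v-\lambda^2$. A node is stored only once a point has visited it, and is \emph{full} when it has $kq$ pivots.

\begin{algorithm}[H]
\caption{\textsc{SimplexForest}}\label{alg:forest}
\smallskip
\textbf{Input parameters:} Number of balls $k$, accuracy $\eps\le\frac12$, scale $\sigma=1$.
\begin{enumerate}
\item When a point $p$ arrives, find a root whose ball contains $p$. If there is none, create a root with center $p$ and squared radius $4$. Starting at this root, repeat the following at the current node $v$.
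\begin{itemize}
\item If $v$ is full, \emph{drop} $p$ at $v$ and stop.
\item Otherwise, if the ball of some child of $v$ contains $p$, move to that child.
\item Otherwise, append $p$ to the pivots of $v$ and stop.
\end{itemize}
\item At the moment a node $v$ becomes full, fix its set $Y_v$ of \emph{candidates}: all averages of $Q$ centers of currently full nodes, including $v$, with repetition allowed. From then on, for each $y\in Y_v$, keep a \emph{witness} $w_{v,y}$ that is farthest from $y$ among the points dropped at $v$.
\item At the end, for each node $v$ at which some point was dropped, let
\[
F_v=B_v\cap\bigcap_{y\in Y_v}B(y,\norm{w_{v,y}-y}).
\]
Let $F$ be the union of these sets and all pivots. Return $k$ balls of the smallest common radius that cover $F$.
\end{enumerate}
\end{algorithm}

Every input point is a pivot or lies in some $F_v$, so the output covers the stream. For the rest of this appendix, fix $k$ balls of radius $r\le1$ that cover the stream, and call their centers the \emph{true centers}.

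The centers of the roots are input points more than $2$ apart, so there are at most $k$ roots. Each node has at most $kq+1$ children, and a visited node has depth at most $4/\lambda^2$. Hence there are at most $K=k(kq+2)^{4/\lambda^2}$ stored nodes, each with at most $kq$ pivots and $K^Q$ witnesses. All centers and candidates are determined by the centers of the roots, the pivots, and the order in which nodes became full. For constant $\eps$, the routine thus stores $(2k)^{O(1)}$ points.

\subsection{Full Nodes Locate a Center}

\begin{lemma}\label{lem:full}
For every full node $v$ there is a true center $c$ with $\norm{z_v-c}^2+t_v\le(r+6\eps)^2$.
\end{lemma}
\begin{proof}
Write $z=z_v$ and $t=t_v$, so that $0\le t\le4$. A pivot $x$ lies in $B_v$ but not in the ball of the concentric child, so
\[
t-\lambda^2<\norm{x-z}^2\le t.
\]
A later pivot $x'$ does not lie in the ball of the child defined by $x$, so
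\[
t-\lambda^2<\norm{x'-z-\lambda(x-z)}^2\le t-2\lambda\inner{x-z,x'-z}+4\lambda^2.
\]
Thus $\inner{x-z,x'-z}\le3\lambda$ for any two entries of the pivot list.

Some $q$ of the $kq$ entries, say $x_1,\dots,x_q$, are within $r$ of the same true center $c$. Their mean $\bar x$ satisfies $\norm{\bar x-z}^2\le4/q+3\lambda\le7\lambda$. Applying Lemma~\ref{lem:variance} at $c$ and at $z$,
\[
r^2\ge\frac1q\sum_i\norm{x_i-c}^2=\norm{\bar x-c}^2+\frac1q\sum_i\norm{x_i-z}^2-\norm{\bar x-z}^2\ge\norm{\bar x-c}^2+t-8\lambda.
\]
By the triangle inequality in $\R^{d+1}$,
\[
\sqrt{\norm{z-c}^2+t}\le\norm{z-\bar x}+\sqrt{\norm{\bar x-c}^2+t}\le\sqrt{7\lambda}+\sqrt{r^2+8\lambda}\le r+6\eps.\qedhere
\]
\end{proof}

It follows at once that $B_v\subseteq B(c,\sqrt2(r+6\eps))$. The witnesses let us improve this constant.

\subsection{Going Below \texorpdfstring{$\sqrt2$}{sqrt(2)}}

\begin{lemma}\label{lem:beat}
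The set $F$ can be covered by $k$ balls of radius $(1-\theta^2/2)\sqrt2\cdot(r+6\eps)$.
\end{lemma}
\begin{proof}
In this proof we measure lengths in units of $r+6\eps$. Then every input point is within $1$ of a true center. Let $\rho_v$ be the radius of $B_v$. By Lemma~\ref{lem:full}, we can assign each full node $v$ to a true center $c$ with
\begin{equation}\label{eq:assigned}
\norm{z_v-c}^2+\rho_v^2\le1.
\end{equation}

Fix a true center $c$, and list its nodes $v_1,v_2,\dots$ in the order in which they became full. Call $v_j$ \emph{early} if the convex hull of $z_{v_1},\dots,z_{v_j}$ is at distance more than $\theta$ from $c$, and \emph{late} otherwise. The early nodes form an initial segment of the list. If there are any, separation gives a unit vector $u$ with $\inner{z_v-c,u}\ge\theta$ for all early $v$, and we set $c'=c+\theta u$. If there are none, we set $c'=c$.

We show that every point of $F$ is within $(1-\theta^2/2)\sqrt2$ of one of the $k$ shifted centers. Every input point, and hence every pivot and witness, is within $1+\theta$ of one. It remains to consider $p\in F_v$. Let $c$ be the center to which $v$ is assigned. There are two cases.

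\begin{itemize}
\item \textbf{$v$ is early.} Then
\[
\norm{z_v-c'}^2=\norm{z_v-c}^2-2\theta\inner{z_v-c,u}+\theta^2\le\norm{z_v-c}^2-\theta^2.
\]
By~\eqref{eq:assigned} and Cauchy--Schwarz,
\[
\norm{p-c'}\le\rho_v+\norm{z_v-c'}\le\sqrt{2(1-\theta^2)}\le(1-\theta^2/2)\sqrt2.
\]

\item \textbf{$v=v_j$ is late.} Some convex combination $x$ of $z_{v_1},\dots,z_{v_j}$ is within $\theta$ of $c$. Draw $Q$ of these centers independently, with the weights of that combination. They all lie within $1$ of $c$, so their average has expected squared distance at most $1/Q=\theta^2$ from $x$. Hence some candidate $y\in Y_v$ has $\norm{y-c}\le2\theta$. Let $w=w_{v,y}$. Since $p\in F_v$ we have $\norm{w-y}\ge\norm{p-y}$, and therefore
\[
\norm{w-c}\ge\norm{p-c}-4\theta.
\]

If $\norm{p-c}\le\sqrt2-2\theta$, then $\norm{p-c'}\le\sqrt2-\theta$, which suffices. Otherwise $\norm{p-c}>\sqrt2-2\theta$ and $\norm{w-c}>\sqrt2-6\theta$. Let $z^*=2z_v-c$. By the parallelogram law and~\eqref{eq:assigned}, every $a\in B_v$ satisfies
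\[
\norm{a-c}^2+\norm{a-z^*}^2=2\norm{a-z_v}^2+2\norm{z_v-c}^2\le2.
\]
Taking $a=p$ and $a=w$ gives $\norm{p-z^*}^2\le6\theta$ and $\norm{w-z^*}^2\le18\theta$. So $\norm{p-w}\le7\sqrt\theta=0.35$. As $w$ is an input point, $p$ is within $1.35+\theta<1.36$ of some shifted center, which also suffices.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
By Lemma~\ref{lem:beat}, \textsc{SimplexForest} is an $(\alpha,9)$-routine with $\alpha=(1-\frac1{320000})\sqrt2$. Run \textsc{AllScales} with this routine and $\eps=10^{-8}$. By Lemma~\ref{lem:scales}, the factor is $\alpha+160\eps\le(1-10^{-6})\sqrt2$. There are constantly many copies of the routine, and each stores $(2k)^{O(1)}$ points.
\end{proof}

\section{Geometry Results}\label{app:geometry}

The following facts are classical.

\begin{lemma}\label{lem:variance}
Let $X$ be a bounded random vector in a separable Hilbert space, and let $X'$ be an independent copy. For every point $y$,
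\[
\E\norm{X-y}^2=\norm{\E X-y}^2+\tfrac12\E\norm{X-X'}^2.
\]
\end{lemma}
\begin{proof}
Expanding around $\E X$ shows that both sides equal $\norm{\E X-y}^2+\E\norm{X-\E X}^2$.
\end{proof}

\begin{lemma}\label{lem:contact}
Let $B(y,R)$ be the minimum enclosing ball of a finite union of balls $B(c_i,r_i)$ with $r_i\ge0$. Then $y$ lies in the convex hull of those $c_i$ for which $\norm{c_i-y}+r_i=R$.
\end{lemma}
\begin{proof}
If not, some vector $u$ has $\inner{c_i-y,u}>0$ for all these $i$. Moving $y$ slightly along $u$ makes $\norm{c_i-y}+r_i<R$ for these $i$, and preserves this strict inequality for the others. This contradicts the minimality of $R$.
\end{proof}

\begin{lemma}\label{lem:pythagoras}
If a finite set $S$ has minimum enclosing ball $B(c,r)$, then every point $x$ satisfies
\[
\max_{p\in S}\norm{p-x}^2\ge r^2+\norm{x-c}^2.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:contact} with all radii zero, there is a random point $X\in S$ with $\E X=c$ such that $\norm{X-c}=r$ always. Lemma~\ref{lem:variance} then gives $\E\norm{X-x}^2=\norm{c-x}^2+r^2$.
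\end{proof}

\end{document}
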